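\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\Q{\mathbb{Q}}
\newcommand\D{\mathcal{D}}
\newcommand\OO{\mathcal{O}}
\newcommand\PP{\mathcal{P}}
\newcommand\eps{\varepsilon}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Res{\operatorname{Res}}
\newcommand\disc{\operatorname{disc}}

\begin{document}

\title{The logarithmically averaged Chowla conjecture over $\F_q[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

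\begin{abstract}
Let $\F_q$ be an arbitrary finite field, and let $\lambda$ be the Liouville function of $\F_q[t]$. We show that for every $k$ and all distinct $h_1,\dots,h_k$, the average of $\lambda(f+h_1)\cdots\lambda(f+h_k)$ over monic $f$ of degree $n$ tends to zero as $n\to\infty$ outside a set of density zero. This proves the logarithmically averaged Chowla and Sarnak conjectures over $\F_q[t]$. The main step is to bound the Gowers--Host--Kra seminorms of $\lambda$ for the translation action of $\F_q[t]\cong\F_p^\omega$, which we do by restricting the action to many different subgroups of infinite index. For even $q$ we also obtain the two-point conjecture with no exceptional degrees.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Correlations of the Liouville function}

Our subject is the Liouville function of a polynomial ring over a fixed finite field. We start with the notation.

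\begin{definition}[The Liouville function]
Fix a power $q$ of a prime $p$, and put $A:=\F_q[t]$ and $K:=\F_q(t)$. Let $M_n$ be the set of monic polynomials of degree $n$, let $G_n$ be the group of polynomials of degree less than $n$, and put $|f|:=q^{\deg f}$. A \emph{prime} is a monic irreducible polynomial. We set $\lambda(f):=(-1)^j$ if $f$ has $j$ prime factors counted with multiplicity, and $\lambda(0):=0$. The M\"obius function $\mu$ equals $\lambda$ on squarefree polynomials and vanishes elsewhere. A function on $A$ is \emph{periodic} if it factors through $A/QA$ for some $Q\neq0$.
\end{definition}

We write $\E$ for the average over a finite set, and $A^p$, $K^p$ for the sets of $p$-th powers. Implied constants may depend on $q$. The symbol $o(1)$ refers to the limit $n\to\infty$ with all other parameters fixed.

The analogue for $A$ of the conjecture of Chowla \cite{chowla} asserts that
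\begin{equation}\label{chowla}
\E_{f\in M_n}\lambda(f+h_1)\cdots\lambda(f+h_k)=o(1)
\end{equation}
whenever $k\geq1$ and $h_1,\dots,h_k\in A$ are distinct. Its \emph{logarithmically averaged} form asserts that
\begin{equation}\label{logchowla}
\lim_{N\to\infty}\frac1N\sum_{\substack{f\text{ monic}\\ \deg f\leq N}}\frac{\lambda(f+h_1)\cdots\lambda(f+h_k)}{|f|}=0 .
\end{equation}

Over the integers, the logarithmic form was proved for $k=2$ by Tao \cite{tao-two} and for odd $k$ by Tao and Ter\"av\"ainen \cite{tt-odd}. Over function fields, Carmon and Rudnick \cite{cr} and Carmon \cite{carmon} treated the limit $q\to\infty$ with $n$ fixed. For fixed $q$, Sawin and Shusterman \cite{ss} proved the M\"obius version of \eqref{chowla}, with a power saving, when $p$ is odd and $q>p^2k^2e^2$. Klurman, Mangerel and Ter\"av\"ainen \cite{kmt} proved \eqref{logchowla} for $k=2$ and every $q$. For a given $q$ these results cover only finitely many $k$. As far as we know, \eqref{logchowla} has not been established for all $k$ over any one field.

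\subsection{Uniformity seminorms along subgroups}

The additive group of $A$ is isomorphic to $\F_p^\omega$. Its finite subgroups act on $M_n$ by translation once $n$ is large.

\begin{definition}[Gowers--Host--Kra seminorms, cf.\ \cite{btz}]
Let $V$ be a subgroup of $G_n$, let $k\geq1$, and let $F:M_n\to\R$. We define
\[
\|F\|_{U^k(M_n,V)}^{2^k}:=\E_{f\in M_n}\E_{v\in V^k}\prod_{\omega\in\{0,1\}^k}F(f+\omega\cdot v),
\]
where $\omega\cdot v:=\omega_1v_1+\dots+\omega_kv_k$.
\end{definition}

Bergelson, Tao and Ziegler \cite{btz} showed that for actions of $\F_p^\omega$ the only obstructions to uniformity are phase polynomials of bounded degree; see also \cite{tz}. A phase polynomial remains a phase polynomial on each coset of any subgroup, however sparse. A failure of uniformity must therefore be visible along every infinite subgroup, and we may test different parts of a function along different subgroups.

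Over $\Z$ this freedom is of little use, because every infinite subgroup has finite index. The group $A$, however, contains the subgroups $wA^p$, which have infinite index, and along these $\lambda$ can be computed explicitly. The proof does not invoke the inverse theorem of \cite{btz}. The principle just described enters through an elementary inequality, Lemma \ref{basic}(ii), which gives better bounds.

\subsection{Main results}

\begin{theorem}[Chowla's conjecture in almost all degrees]\label{main}
Let $q$ be any prime power, let $k\geq1$, let $h_1,\dots,h_k\in A$ be distinct, and let $\rho:A\to[-1,1]$ be periodic. Put
\[
c(n):=\E_{f\in M_n}\rho(f)\lambda(f+h_1)\cdots\lambda(f+h_k).
\]
Then
\[
\lim_{N\to\infty}\ \sup_{N_0\geq0}\ \frac1N\sum_{N_0<n\leq N_0+N}|c(n)|=0 .
\]
In particular \eqref{logchowla} holds. The same is true with some or all of the factors $\lambda$ replaced by $\mu$.
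\end{theorem}

We deduce this from the following estimate, which has no exceptional degrees. Throughout the paper we put
\[
\kappa:=p\quad\text{if $p$ is odd},\qquad \kappa:=4\quad\text{if $p=2$}.
\]

\begin{theorem}[Local uniformity]\label{unif}
Let $q$ be any prime power, let $k\geq1$, and let $D\in A$ be non-zero. Then for all $H\geq1$,
\[
\limsup_{n\to\infty}\|\lambda\|_{U^k(M_n,DG_H)}\ll_{k,D}q^{-H/(2^{k+1}\kappa^2)} .
\]
\end{theorem}

Two corollaries are proved in Appendix \ref{cor-sec}. The first should be compared with \cite{mrttz}, where a similar statement is proved over $\Z$ for intervals that are not too short.

\begin{corollary}[Phase polynomials in short intervals]\label{phase}
Let $k\geq1$, and let $H=H(n)\leq n$ tend to infinity arbitrarily slowly. Then
\[
\E_{f\in M_n}\sup_P\big|\E_{h\in G_H}\lambda(f+h)e^{2\pi iP(h)}\big|=o(1),
\]
where $P$ ranges over all maps $G_H\to\R/\Z$ whose $k$-fold differences vanish.
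\end{corollary}

\begin{corollary}[Logarithmic Sarnak conjecture]\label{sarnak}
Let $(T_f)_{f\in A}$ be an action of $A$ by homeomorphisms on a compact metric space $Z$, with zero topological entropy. Then for every continuous $F:Z\to\R$ and every $z\in Z$,
\[
\lim_{N\to\infty}\frac1N\sum_{n\leq N}\big|\E_{f\in M_n}\lambda(f)F(T_fz)\big|=0 .
\]
\end{corollary}

In characteristic two the method gives slightly more.

\begin{theorem}[Two-point correlations for even $q$]\label{two}
If $q$ is even and $h\in A$ is non-zero, then $\E_{f\in M_n}\lambda(f)\lambda(f+h)=o(1)$.
\end{theorem}

\begin{remark}
Apart from Theorem \ref{two}, we do not remove the exceptional degrees, so we do not prove \eqref{chowla} itself. In the range $q>p^2k^2e^2$ with $p$ odd, the theorem of \cite{ss} is much stronger than ours.
\end{remark}

\subsection{Overview of the structure of the paper}

The proof is a sequence of reductions. In Section \ref{entropy-sec} we deduce Theorem \ref{main} from Theorem \ref{unif}. Over $\Z$ this implication is due to Tao \cite{tao-equiv}. We use his entropy decrement argument, in the conditional form found in work of Tao and Ter\"av\"ainen \cite{tt-odd, tt-scales}. The exponential decay in Theorem \ref{unif} lets us avoid sieve theory.

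Suppose that $p$ is odd. On a coset $f+wA^p$, the M\"obius function is essentially a quadratic Dirichlet character whose modulus is the Wronskian $wf'-w'f$. Formulae of this kind go back to Conrad, Conrad and Gross \cite{ccg}, and the case $w=1$ is the starting point of \cite{ss}. The modulus has degree about $n$, while the coset has only about $n/p$ free coefficients, so the character sums are short. Sawin and Shusterman bound them by \'etale cohomology, which forces $q$ to be large. We use the differencing method of Heath-Brown \cite{hb} and Graham and Ringrose \cite{gr}. This works for every $q$ and $k$, but only when the modulus has enough small prime factors. For a given $w$, that happens for only a small positive proportion of $f$.

The main new step is to let $w$ vary. The set of favourable $f$ for $w$ is invariant under $wA^p$, and any $p$ of these subgroups in general position generate a subgroup of finite index in $A$. It follows that the favourable sets for different $w$ are nearly independent, and so they cover almost all of $M_n$. We then bound the seminorm on each set using its own subgroup. This is done in Sections \ref{frob-sec} and \ref{weight-sec}, and the character sums are estimated in Sections \ref{short-sec} and \ref{odd-sec}.

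When $p=2$ a single subgroup, that of fourth powers, is enough. In Section \ref{even-sec} we compute discriminants modulo $8$ and find that $\mu$ is a Kloosterman phase on its cosets.

\section{Reduction to local uniformity}\label{entropy-sec}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{unif}]
We have $\mu=\lambda\mu^2$. Outside a proportion $O(q^{-z})$ of $M_n$, the function $\mu^2$ agrees with the periodic function that tests for squares of primes of degree at most $z$. So it suffices to treat $\lambda$.

After translating $f$ we may assume that $h_1=0$. Let $Q$ be a monic period of $\rho$, put $D:=Qh_2\cdots h_k$, and choose $C\geq1$ with all $h_i\in G_C$. Implied constants in this proof may depend on these data. Let $\PP_d$ be the set of primes of degree $d$ that are congruent to $1$ modulo $Q$. By the prime number theorem in progressions \cite[Theorem 4.8]{rosen}, there is $d_0>\deg D$ such that $|\PP_d|\gg q^d/d$ for all $d\geq d_0$. Fix $d_1>d_0$, let $d_0\leq d\leq d_1$, and let $n$ be large depending on $d_1$. We compare $c(n-d)$ with
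\[
T(n,d):=\E_{u\in\PP_d}\E_{f\in M_n}\rho(f)\prod_{i=1}^k\lambda(f+uh_i).
\]

We first bound $T(n,d)$. Write the average over $\PP_d$ as an average over $M_d$ with a weight $\theta(u)=O(d)$. Put $V:=DG_{d-\deg D}$ and substitute
\[
f=x+v_1+\dots+v_k,\qquad u=u_0-\sum_{i=2}^kv_i/h_i,
\]
where $x\in M_n$, $u_0\in M_d$ and $v_1,\dots,v_k\in V$ are uniform and independent. Then $\rho(f)=\rho(x)$, the weight $\theta(u)$ does not depend on $v_1$, and $f+uh_i$ does not depend on $v_i$ for $i\geq2$. Lemma \ref{basic}(iii) and Jensen's inequality give $|T(n,d)|\ll d\,\|\lambda\|_{U^k(M_n,V)}$. By Theorem \ref{unif},
\begin{equation}\label{Tsmall}
\sum_{d=d_0}^{d_1}\frac{|T(n,d)|^2}{d}\ll1
\end{equation}
for $n$ large enough, with a constant independent of $d_1$.

Now let $f$ be uniform in $M_n$, and consider the random variables
\begin{gather*}
X_d:=(\lambda(f+h))_{h\in G_{d+C}},\qquad Y_d:=(f\bmod u)_{u\in\PP_d},\\
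Z_d:=(f\bmod Q,\,Y_{d_0},\dots,Y_{d-1}).
\end{gather*}
For large $n$, all the residues that occur here are uniform and independent. Writing $\mathbf H$ for entropy and $\mathbf I$ for mutual information, we therefore have
\[
I_d:=\mathbf I(X_d,Z_d;Y_d)=\mathbf H(X_d\mid Z_d)-\mathbf H(X_d\mid Z_{d+1}).
\]
The variable $X_{d+1}$ consists of $q$ translates of $X_d$. A translation preserves the law of $f$ and permutes the values of $Z_{d+1}$. Hence
\[
\mathbf H(X_{d+1}\mid Z_{d+1})\leq q\,\mathbf H(X_d\mid Z_{d+1})=q\big(\mathbf H(X_d\mid Z_d)-I_d\big).
\]
Since $0\leq\mathbf H(X_d\mid Z_d)\leq q^{d+C}\log2$, we may divide by $q^{d+C+1}$ and telescope to get
\begin{equation}\label{decrement}
\sum_{d=d_0}^{d_1}q^{-d-C}I_d\leq\log2 .
\end{equation}

For $u\in\PP_d$ and $r\in G_d$, put $a_u(r):=\rho(f+r)\prod_i\lambda(f+r+uh_i)$. This function of $u$ and $r$ is determined by $(X_d,Z_d)$. Let $r_u\in G_d$ be the residue of $-f$ modulo $u$, and put
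\[
\Xi:=\E_{u\in\PP_d}\big(a_u(r_u)-\E_{r\in G_d}a_u(r)\big).
\]
The polynomial $f+r_u$ is uniform on $uM_{n-d}$. As $\lambda(u)=-1$ and $u\equiv1\pmod Q$, the mean of $\Xi$ is $(-1)^kc(n-d)-T(n,d)$.

Let $\Xi'$ be defined like $\Xi$, but with the $r_u$ taken from an independent copy of $Y_d$. Hoeffding's lemma gives $\E e^{\tau\Xi'}\leq\exp(\tau^2/(2|\PP_d|))$ for all real $\tau$. The variational formula for relative entropy gives $\tau\E\Xi\leq I_d+\log\E e^{\tau\Xi'}$. Optimizing in $\tau$, we obtain
\[
\big|(-1)^kc(n-d)-T(n,d)\big|^2\leq\frac{2I_d}{|\PP_d|}\ll\frac{dI_d}{q^d}.
\]
With \eqref{Tsmall} and \eqref{decrement}, this shows that $\sum_{d=d_0}^{d_1}|c(n-d)|^2/d\ll1$ for all $n$ large depending on $d_1$. Averaging over $N$ consecutive values of $n$ gives
\[
\Big(\sum_{d=d_0}^{d_1}\frac1d\Big)\cdot\frac1N\sum_{N_0<n\leq N_0+N}|c(n)|^2\ll1+O_{d_1}(1/N),
\]
uniformly in $N_0$. The claim follows on letting $N\to\infty$ and then $d_1\to\infty$.
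\end{proof}

It remains to prove Theorem \ref{unif}.

\section{Reduction to correlations along Frobenius subgroups}\label{frob-sec}

For non-zero $w\in A$ we define the Wronskian
\[
W_w(f):=wf'-w'f=w^2(f/w)'.
\]
The map $W_w$ is $A^p$-linear. Its kernel is $A\cap wK^p$, which is a free $A^p$-module of rank one. Consequently,
\begin{equation}\label{fibre}
|\{f\in G_{n+1}:W_w(f)=a\}|\leq q^{n/p+1}\qquad\text{for every }a\in A.
\end{equation}
If $g$ is squarefree and coprime to $w\Delta$, then $W_w(g\Delta a)\equiv wg'\Delta a\pmod g$, and so
\begin{equation}\label{onto}
W_w\text{ maps }\Delta A\text{ onto }A/gA.
\end{equation}

\begin{definition}[Good polynomials]
Let $p$ be odd, and fix real numbers $\alpha,\beta$ with
\[
\frac{p-2}{p(p-1)}<\alpha<\beta<\frac1p .
\]
Let $\D$ be the set of products of $p-1$ distinct primes with degrees in $[\alpha n,\beta n]$. We call $f\in M_n$ \emph{$w$-good} if $W_w(f)$ is non-zero and has a divisor in $\D$. We write $S_w:=wA^p\cap G_n$.
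\end{definition}

The set of $w$-good polynomials is invariant under translation by $S_w$. Theorem \ref{unif} will follow from the next two results.

\begin{theorem}[Second reduction]\label{frob}
Let $k\geq1$ and let $h_1,\dots,h_k\in A$ be distinct.
\begin{itemize}
\item[(i)] Let $p$ be odd and $w\neq0$. For each $n$, let $\xi_n:M_n\to[-1,1]$ be $S_w$-invariant and supported on $w$-good polynomials. Then
\[
\E_{f\in M_n}\xi_n(f)\prod_{i=1}^k\lambda(f+wh_i^p)=o(1).
\]
\item[(ii)] Let $p=2$, and let $\rho:A\to[-1,1]$ be periodic. Then
\[
\E_{f\in M_n}\rho(f)\prod_{i=1}^k\lambda(f+h_i^4)=o(1).
\]
\end{itemize}
\end{theorem}

\begin{proposition}[Approximate partition of unity]\label{weights}
Let $p$ be odd, let $l\geq1$, and put $\mathcal W:=\{(t-a^p)^{p-1}:a\in G_l\}$. For all large $n$ there are functions $X_w:M_n\to[0,C_p]$, indexed by $w\in\mathcal W$, such that $X_w$ is $S_w$-invariant and supported on $w$-good polynomials, and
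\[
\limsup_{n\to\infty}\E_{f\in M_n}\big|\E_{w\in\mathcal W}X_w(f)-1\big|^2\leq pC_p^2q^{-l}.
\]
Here $C_p$ depends only on $p$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{unif} assuming Theorem \ref{frob} and Proposition \ref{weights}]
Let $l$ be the largest integer with $\kappa^2l+\kappa\deg D\leq H$. We may assume $l\geq1$, since the seminorm is at most $1$. For odd $p$, take $\mathcal W$ and $X_w$ from Proposition \ref{weights}. For $p=2$, put $\mathcal W:=\{1\}$ and $X_1:=1$. In both cases $\deg w\leq\kappa(\kappa-1)l$ for $w\in\mathcal W$, so
\[
V_w:=\{w(Dh)^\kappa:h\in G_l\}
\]
is a subgroup of $DG_H$ of order $q^l$. For large $n$ the function $X_w$ is $V_w$-invariant, and hence
\[
\|\lambda X_w\|_{U^k(M_n,V_w)}^{2^k}=\E_{v\in V_w^k}\E_{f\in M_n}X_w(f)^{2^k}\prod_{\omega\in\{0,1\}^k}\lambda(f+\omega\cdot v).
\]
The $2^k$ shifts $\omega\cdot v$ are distinct for all but a proportion $4^kq^{-l}$ of the $v$. When they are distinct, the inner average is $o(1)$ by Theorem \ref{frob}. So the left side is at most $O_k(q^{-l})+o(1)$.

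Put $X:=\E_{w\in\mathcal W}X_w$. By Lemma \ref{basic}(i) and (ii),
\begin{align*}
\|\lambda\|_{U^k(M_n,DG_H)}&\leq\E_{w\in\mathcal W}\|\lambda X_w\|_{U^k(M_n,V_w)}+\|\lambda(1-X)\|_{U^k(M_n,DG_H)}\\
&\ll_kq^{-l/2^k}+\big(\E_{f\in M_n}|1-X(f)|^2\big)^{1/2^{k+1}}+o(1).
\end{align*}
The right side is $O_k(q^{-l/2^{k+1}})+o(1)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two} assuming Theorem \ref{frob}]
Write $h=c^4h_0$ with $c\in\F_q^\times$ and $h_0$ monic. Then
\[
\lambda(f)\lambda(f+h)=\lambda(h_0^3f)\,\lambda\big(h_0^3f+(ch_0)^4\big).
\]
Apply Theorem \ref{frob}(ii) in degree $n+3\deg h_0$, with $\rho$ the indicator function of $h_0^3A$.
\end{proof}

\section{Construction of the weights}\label{weight-sec}

In this section $p$ is odd, $l$ is fixed, and we prove Proposition \ref{weights}.

\begin{lemma}[General position]\label{span}
We have $|\mathcal W|=q^l$. There are a non-zero $\Delta\in A$ and an integer $R\geq\deg\Delta$, independent of $n$, such that
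\[
\Lambda:=\Delta G_{n-R}\subset S_{w_1}+\dots+S_{w_p}
\]
for all distinct $w_1,\dots,w_p\in\mathcal W$.
\end{lemma}

\begin{proof}
The elements $1,t,\dots,t^{p-1}$ form a basis of $A$ over $A^p$. In this basis $(t-a^p)^{p-1}$ has coordinates $\binom{p-1}{i}(-a^p)^{p-1-i}$, and the binomial coefficients are non-zero modulo $p$. By the Vandermonde determinant, any $p$ distinct values of $a$ give a basis of $K$ over $K^p$. In particular $|\mathcal W|=q^l$.

Clearing denominators, we find a non-zero $\Delta\in A^p$ such that, for each choice of $w_1,\dots,w_p$ and each $0\leq i<p$, we have $\Delta t^i=\sum_jw_jb_{ij}^p$ with $b_{ij}\in A$. Any $f\in G_{n-R}$ can be written as $\sum_it^ia_i^p$ with $a_i^p\in G_{n-R}$. Then $\Delta f=\sum_jw_j(\sum_ib_{ij}a_i)^p$, and the $j$-th summand lies in $S_{w_j}$ if $R$ is large enough.
\end{proof}

We record three facts about $\D$, valid for $w\in\mathcal W$ and large $n$. First, the prime number theorem gives
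\[
\sum_{g\in\D}\frac1{|g|}=\sigma+o(1),\qquad\text{where }\sigma:=\frac{(\log(\beta/\alpha))^{p-1}}{(p-1)!}>0 .
\]
Second, if $\deg f\leq n$ and $W_w(f)\neq0$, then $W_w(f)$ has degree at most $2n$, so it has at most $B:=2^{2/\alpha}$ divisors in $\D$. Third, $|\D|\leq2q^{(p-1)\beta n}$ and $(p-1)\beta<1-1/p$. By \eqref{fibre}, for any set $E\subset G_{n+1}$ with $|E|\geq q^{n-O(1)}$ we therefore have
\begin{equation}\label{zero}
|\D|\cdot\E_{f\in E}1_{W_w(f)=0}=o(1).
\end{equation}

Let $\D_w$ be the set of $g\in\D$ such that $W_w$ maps $\Lambda$ onto $A/gA$.

\begin{lemma}[Level of distribution]\label{level}
For each $w\in\mathcal W$ we have $\sum_{g\in\D\setminus\D_w}1/|g|=o(1)$.
\end{lemma}

\begin{proof}
Let $g\in\D\setminus\D_w$, and let $V_m$ be the image of $\Delta G_m$ in $A/gA$ under $W_w$. These are increasing $\F_q$-subspaces, and $t^pV_m\subset V_{m+p}$. Suppose that $m\geq p$ and $V_{m+p}=V_m$. Then $V_m$ is an $A^p$-module, so it contains the image of $\Delta A$, which is all of $A/gA$ by \eqref{onto}.

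Fix $j\geq1$. Since $V_{n-R}\neq A/gA$, it follows that the chain
\[
V_{n-R-pj}\subset V_{n-R-p(j-1)}\subset\dots\subset V_{n-R}
\]
is strictly increasing for large $n$. Thus $|V_{n-R-pj}|\leq q^{-j}|g|$. So a uniform element $f$ of $E:=\Delta G_{n-R-pj}$ satisfies $g\mid W_w(f)$ with probability at least $q^j/|g|$. Summing over $g$ and using \eqref{zero}, we get
\[
q^j\sum_{g\in\D\setminus\D_w}\frac1{|g|}\leq\E_{f\in E}\sum_{g\in\D}1_{g\mid W_w(f)}\leq B+o(1).
\]
As $j$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weights}]
Put $\sigma_w:=\sum_{g\in\D_w}1/|g|$, which is $\sigma+o(1)$ by Lemma \ref{level}, and define
\[
X_w(f):=\frac{1_{W_w(f)\neq0}}{\sigma_w}\sum_{g\in\D_w}1_{g\mid W_w(f)} .
\]
This function is $S_w$-invariant, is supported on $w$-good polynomials, and is at most $C_p:=2B/\sigma$ for large $n$.

On any coset of $\Lambda$ in $M_n$, a given $g\in\D_w$ divides $W_w(f)$ with probability exactly $1/|g|$. By \eqref{zero}, the mean of $X_w$ on each such coset is $1+o(1)$, uniformly in the coset. Let $Y_w$ be $X_w$ minus its mean on cosets of $\Lambda$. It suffices to bound $\E_wY_w$ in $L^2$.

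Identify $M_n$ with the group $G_n$ by translation. The Fourier transform of $Y_w$ is supported on characters that are trivial on $S_w$ and non-trivial on $\Lambda$. By Lemma \ref{span}, any one character has this property for at most $p-1$ values of $w$. Parseval's identity and the Cauchy--Schwarz inequality give
\[
\E_f\big|\E_{w\in\mathcal W}Y_w(f)\big|^2\leq\frac{p-1}{|\mathcal W|^2}\sum_{w\in\mathcal W}\E_f|Y_w(f)|^2\leq(p-1)C_p^2q^{-l}.\qedhere
\]
\end{proof}

Only Theorem \ref{frob} is left to prove.

\section{Reduction to short character sums}\label{short-sec}

Fix $w$ and $h_1,\dots,h_k$ as in Theorem \ref{frob}, with $w:=1$ if $p=2$. For monic $Q$ and non-zero $f$, define
\[
\lambda_Q(f):=\lambda(u)\mu(f/u),\qquad\text{where }u:=\gcd(f,wQ^\kappa).
\]
We also put
\[
y:=\lceil n^{1/4}\rceil,\qquad L:=\lfloor n/\kappa\rfloor-2y .
\]
A prime is called \emph{small} if its degree is at most $y$, and \emph{large} otherwise. We take $n$ so large that $wQ^\kappa$ and all the $h_i$ have degree less than $y$. Then $\deg(wQ^\kappa s^\kappa)<n-4y$ for every $s\in G_L$.

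\begin{theorem}[Third reduction]\label{short}
Fix a monic $Q$, and for $f\in M_n$ put
\[
\Phi_f(s):=\prod_{i=1}^k\lambda_Q(f+wh_i^\kappa+wQ^\kappa s^\kappa).
\]
There is a set $E_n\subset M_n$ of size $o(q^n)$ such that $\E_{s\in G_L}\Phi_f(s)=o(1)$, uniformly over all $f\in M_n\setminus E_n$ if $p=2$, and uniformly over all $w$-good $f\in M_n\setminus E_n$ if $p$ is odd.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{frob} assuming Theorem \ref{short}]
We have $\lambda_Q(f)=\lambda(f)$ unless $\pi^{a+2}\mid f$ for some prime $\pi$, where $\pi^a$ is the exact power of $\pi$ dividing $wQ^\kappa$. Given $\delta>0$, we can thus choose $Q$ so that $\lambda_Q=\lambda$ outside a proportion $\delta$ of $M_n$, for all $n$. In case (ii) we also take $Q$ to be a period of $\rho$. Replacing $\lambda$ by $\lambda_Q$ changes the average by at most $2k\delta$.

The weight $\xi_n$ or $\rho$ is invariant under $f\mapsto f+wQ^\kappa s^\kappa$ for $s\in G_L$. Making this substitution and averaging over $s$, we see from Theorem \ref{short} that the new average is $o(1)$. Now let $\delta\to0$.
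\end{proof}

To prepare for the proof of Theorem \ref{short}, put
\[
u_i:=\gcd(f+wh_i^\kappa,wQ^\kappa),\qquad f_i:=\frac{f+wh_i^\kappa}{u_i},\qquad w_i:=\frac{wQ^\kappa}{u_i}.
\]
Then $f_i$ is monic and coprime to $w_i$. Adding $wQ^\kappa s^\kappa$ does not change the greatest common divisor, so
\begin{equation}\label{tomu}
\Phi_f(s)=\pm\prod_{i=1}^k\mu(f_i+w_is^\kappa).
\end{equation}
Here and below, the sign $\pm$ does not depend on $s$. We also have
\begin{equation}\label{wronsk}
\frac{f_i}{w_i}=\frac{f/w+h_i^\kappa}{Q^\kappa},\qquad W_{w_i}(f_i)=\frac{Q^\kappa W_w(f)}{u_i^2}.
\end{equation}
In particular, a large prime divides $W_{w_i}(f_i)$ and $W_w(f)$ to the same power.

For a prime $\pi$ write $\F_\pi:=A/\pi A$. If $p$ is odd, let $\chi_\pi$ be the quadratic character of $\F_\pi$, with $\chi_\pi(0)=0$. If $p=2$, let $\psi_\pi(x):=(-1)^{\Tr x}$, where the trace is from $\F_\pi$ to $\F_2$. Both functions are invariant under $x\mapsto x^p$. By a \emph{local factor} at $\pi$ we mean $\tau_\pi:=\chi_\pi$ if $p$ is odd. If $p=2$ we mean any function $\tau_\pi(x):=\psi_\pi(\gamma_\pi/x)$ with $\gamma_\pi\in\F_\pi^\times$, extended by $\tau_\pi(0):=0$.

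We use Weil's bound in the following form. If $c_1,\dots,c_m\in\F_\pi$, and $c_1$ differs from all the other $c_j$, then for every additive character $\psi$ of $\F_\pi$,
\begin{equation}\label{weil}
\Big|\E_{x\in\F_\pi}\psi(x)\prod_{j=1}^m\tau_\pi(x+c_j)\Big|\leq4m|\pi|^{-1/2}.
\end{equation}
For odd $p$ this is the estimate for mixed character sums \cite[Chapter II]{schmidt}, which applies because $\prod_j(x+c_j)$ has a simple root. For $p=2$ it is the estimate for additive characters of rational functions \cite{moreno}, which applies because $\sum_j\gamma_\pi/(x+c_j)$ has a simple pole.

\begin{lemma}[Differencing]\label{diff}
Fix $k,J\geq1$, and let
\[
\Phi(s)=\Phi_1(s)\cdots\Phi_J(s)\prod_{\pi\mid r}\prod_{i=1}^k\tau_\pi(s+b_{\pi,i}),
\]
where the $\tau_\pi$ are local factors and the following hold.
\begin{itemize}
\item[(a)] Each $\Phi_j:A\to[-1,1]$ has a period $Q_j\neq0$ with $\deg Q_j\leq L-y$.
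\item[(b)] The polynomial $r$ is a non-empty product of distinct large primes, is coprime to every $Q_j$, and satisfies $\deg r\leq2L-n^{4/5}$.
\item[(c)] For each $\pi\mid r$, the elements $b_{\pi,1},\dots,b_{\pi,k}\in\F_\pi$ are distinct.
\end{itemize}
Then $\E_{s\in G_L}\Phi(s)=o(1)$, uniformly in all the data other than $k$ and $J$.
\end{lemma}

\begin{proof}
Let $\Phi_0$ be the product over $\pi\mid r$. Replace $s$ by $s+\sum_jQ_jv_j$ and average over $v_1,\dots,v_J\in G_y$. The factor $\Phi_j$ does not depend on $v_j$, so Lemma \ref{basic}(iii) gives
\begin{gather*}
|\E_{s\in G_L}\Phi(s)|^{2^J}\leq\E_{v\in G_y^J}\E_{s\in G_L}\Psi_v(s),\\
\text{where }\Psi_v(s):=\prod_{\omega\in\{0,1\}^J}\Phi_0\Big(s+\sum_j\omega_jQ_jv_j\Big).
\end{gather*}
Put $m:=k2^J$. For $\pi\mid r$, consider the $m$ elements $b_{\pi,i}+\sum_j\omega_jQ_jv_j$ of $\F_\pi$. Each map $v_j\mapsto Q_jv_j$ is injective from $G_y$ to $\F_\pi$. By (c), the element $b_{\pi,1}$ thus occurs exactly once, except for a proportion at most $mq^{-y}$ of the $v$. Since $r$ has at most $n^{3/4}$ prime factors, all but a proportion $o(1)$ of the $v$ have this property for every $\pi\mid r$.

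For such $v$, the Chinese remainder theorem and \eqref{weil} show that each Fourier coefficient of $\Psi_v$ on $A/rA$ is at most $\prod_{\pi\mid r}4m|\pi|^{-1/2}$ in magnitude. The average over $G_L$ is the sum of the coefficients over the annihilator of the image of $G_L$, which has $\max(1,|r|q^{-L})$ elements. If $\deg r\leq L$, the resulting bound is at most $4mq^{-y/2}$ for large $n$. Otherwise it is at most
\[
(4m)^{n^{3/4}}|r|^{1/2}q^{-L}\leq(4m)^{n^{3/4}}q^{-n^{4/5}/2}.
\]
Both quantities are $o(1)$.
\end{proof}

\section{The odd characteristic case}\label{odd-sec}

Let $p$ be odd. The following formula is of the type given in \cite{ccg, ss}.

\begin{proposition}[M\"obius as a quadratic character]\label{oddformula}
Let $f$ be monic of degree $m\geq1$, let $u\neq0$ be coprime to $f$, and suppose that $W:=W_u(f)\neq0$. Then, for all $s$ with $\deg(us^p)<m$,
\[
\mu(f+us^p)=\pm\prod_{\pi^a\Vert W}\chi_\pi(f+us^p)^a .
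\]
\end{proposition}

\begin{proof}
Put $F:=f+us^p$. For $g\in A$, let $N(g)$ be the product of the values of $g$ at the roots of $F$, counted with multiplicity. Let $\chi$ be the quadratic character of $\F_q$. Pellet's formula \cite{swan} states that $\mu(F)=(-1)^m\chi(\disc F)$, and we have $\disc F=(-1)^{m(m-1)/2}N(F')$. Since $uF'-u'F=W$, we get $N(u)N(F')=N(W)$.

For monic $g$, the value $N(g)$ is $(-1)^{m\deg g}$ times the product of the values of $F$ at the roots of $g$. It follows that $N(u)$ is non-zero and independent of $s$, and that $\chi(N(\pi))=\pm\chi_\pi(F)$ for each prime $\pi$. The claim follows on factoring $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{short} for odd $p$]
Write $W:=W_w(f)$. Let $b$ be the product of the distinct small primes dividing $wQW$, and let $\PP$ be the set of large primes that divide $W$ to an odd power. We claim that all but $o(q^n)$ of the $f\in M_n$ satisfy
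\begin{equation}\label{typical}
W\neq0,\qquad\deg b\leq n^{1/2},\qquad\PP\neq\emptyset .
\end{equation}

The first condition follows from \eqref{fibre}. For a small prime $\pi\nmid w$, the residue of $W$ modulo $\pi$ is a linear function of $f\bmod\pi^2$, and is uniform by \eqref{onto}. So $\deg b$ has mean at most $y+O(1)$, and Markov's inequality gives the second condition. If the first two conditions hold and the third fails, then $W$ is a square times a polynomial of degree at most $n^{1/2}$. There are at most $q^{n/2+o(n)}$ such $W$. By \eqref{fibre} they arise from at most $q^{n/2+n/p+o(n)}=o(q^n)$ polynomials $f$. This proves the claim.

Let $f$ be $w$-good and satisfy \eqref{typical}. Apply Proposition \ref{oddformula} to each factor in \eqref{tomu}. By \eqref{wronsk}, the small primes contribute a function $\Phi_1$ with period $b$.

For a large prime $\pi\mid W$, choose $\theta\in\F_\pi$ with $\theta^p=f/w$, and put $b_{\pi,i}:=(\theta+h_i)/Q$. These $k$ elements are distinct. By \eqref{wronsk} we have $f_i+w_is^p=w_i(s+b_{\pi,i})^p$ in $\F_\pi$, so
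\[
\chi_\pi(f_i+w_is^p)=\pm\chi_\pi(s+b_{\pi,i}).
\]
If $\pi$ divides $W$ to an even power, its contribution equals $1$ for all but a proportion $kq^{-y}$ of the $s\in G_L$. We may discard all such primes at a total cost of $O(knq^{-y})=o(1)$. What remains is
\[
\pm\Phi_1(s)\prod_{\pi\in\PP}\prod_{i=1}^k\chi_\pi(s+b_{\pi,i}).
\]

Let $g\in\D$ divide $W$. Let $r$ be the product of the primes of $\PP$ that do not divide $g$. If there are none, let $r$ be any one element of $\PP$. Then
\[
\deg r\leq\max\big(n-(p-1)\alpha n+O(1),\ \beta n\big)\leq2L-n^{4/5}
\]
for large $n$, because $1-(p-1)\alpha<2/p$. The other primes of $\PP$ divide $g$. There are at most $p-1$ of them, and each has degree at most $\beta n\leq L-y$. We treat the contribution of each as a separate factor $\Phi_j$, and apply Lemma \ref{diff} with $J\leq p$.
\end{proof}

\section{The characteristic two case}\label{even-sec}

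Let $p=2$. Then every derivative in $A$ is a square, and in particular so is $W_u(f)=(uf)'$. For $\varphi\in K$ we define the Hasse derivatives by $\varphi(t+z)=\sum_j\varphi^{[j]}(t)z^j$. For $j=1,2,3$ and $a,b\in K$ we have
\begin{equation}\label{hasse}
(a^4\varphi+b^4)^{[j]}=a^4\varphi^{[j]} .
\end{equation}

Periodicity of $\mu$ along fourth powers was discovered in \cite{ccg}, also by lifting to characteristic zero. We need an explicit version.

\begin{proposition}[M\"obius as a Kloosterman phase]\label{evenformula}
Let $f$ be monic of degree $m\geq1$, let $u$ be monic and coprime to $f$, and suppose that $W_u(f)=g^2\neq0$. Put $e:=m+\deg u-1-2\deg g$. For each $\pi^a\Vert g$ there is a function $\eta_\pi:A\to\{-1,0,1\}$ with period $\pi^{2a}$, such that
\[
\mu(f+us^4)=\pm\prod_{\pi\mid g}\eta_\pi(s)\qquad\text{whenever }\deg(us^4)<m-2e .
\]
Suppose that $a=1$ and $\pi\nmid u$, and put $\varphi:=f/u$. Then $\varphi^{[3]}\neq0$ in $\F_\pi$, and
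\[
\eta_\pi(s)=\pm\psi_\pi\bigg(\frac{(\varphi^{[2]})^3}{(\varphi^{[3]})^2\,(\varphi+s^4)}\bigg),
\]
where the right side is read as $0$ if $\varphi+s^4=0$ in $\F_\pi$.
\end{proposition}

\begin{proof}
Let $\OO$ be the ring of integers in the unramified extension of $\Q_2$ with residue field $\F_q$. A unit $1+4x$ is a square in $\OO$ exactly when the residue of $x$ has trace zero over $\F_2$. Since $\OO^\times/(\OO^\times)^2$ is a vector space over $\F_2$, we can choose a character $\chi:\OO^\times\to\{\pm1\}$ with $\chi(1+4x)=(-1)^{\Tr x}$. We extend $\chi$ by zero to $\OO$. Then $\chi$ is multiplicative, and depends only on the residue modulo $8$.

Let $\tilde F\in\OO[t]$ be monic of degree $m$, with squarefree reduction. By Swan's theorem \cite[Theorem 1]{swan}, $\disc\tilde F$ is a square if and only if the number of prime factors of the reduction is congruent to $m$ modulo $2$. The square root of $\disc\tilde F$ is unramified, so $\disc\tilde F$ is a square times an element of $1+4\OO$. Hence $\mu(\tilde F\bmod2)=(-1)^m\chi(\disc\tilde F)$.

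Choose monic lifts $F,U\in\OO[t]$ of $f,u$, and a lift $S$ of $s$ of the same degree as $s$. Put
\[
\tilde F:=F+US^4,\qquad P:=UF'-U'F .
\]
Then $P$ reduces to $g^2$ and has degree at most $m+\deg u-1$. By Hensel's lemma,
\[
P=E_0(1+2E_1)\prod_{\pi^a\Vert g}P_\pi,
\]
where $P_\pi$ is a monic lift of $\pi^{2a}$, $E_0\in\OO^\times$, and $\deg E_1\leq e$. Write $\Res(P_\pi,Y)$ for the product of the values of $Y$ at the roots of $P_\pi$, and define
\[
\eta_\pi(s):=\chi\big(\Res(P_\pi,F+US^4)\big).
\]
If $S_1\equiv S_2$ modulo the ideal $(2,P_\pi)$, then $S_1^4\equiv S_2^4$ modulo $(8,P_\pi)$. So $\eta_\pi(s)$ depends only on $s\bmod\pi^{2a}$. It vanishes exactly when $\pi\mid f+us^4$.

We now prove the product formula. The polynomial $f+us^4$ is coprime to $u$, and $(u(f+us^4))'=g^2$. It is therefore squarefree if and only if it is coprime to $g$. If it is not squarefree, both sides of the formula vanish, so assume that it is. Let $N$ and $\operatorname{tr}$ be the norm and trace from $\OO[t]/(\tilde F)$ to $\OO$. Then $U$ and $P$ are units in this ring. From the identity $U\tilde F'-U'\tilde F=P+4U^2S^3S'$ we get
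\[
N(U)N(\tilde F')\equiv N(P)\big(1+4\operatorname{tr}(U^2S^3S'/P)\big)\pmod8 .
\]
Modulo $2$, the trace here equals $\operatorname{tr}(US^3S'/\tilde F')$. By Euler's formula, this is the coefficient of $t^{m-1}$ in the remainder of $US^3S'$ on division by $\tilde F$. It vanishes because $\deg(US^3S')\leq m-2$. Also, the unit $N(U)=\pm\Res(U,F)$ is independent of $s$. Hence $\mu(f+us^4)=\pm\chi(N(P))$.

Next, we have
\[
N(1+2E_1)\equiv1+2\operatorname{tr}E_1+2\big((\operatorname{tr}E_1)^2-\operatorname{tr}E_1^2\big)\pmod 8 .
\]
By Newton's identities, the right side depends only on the coefficients of $t^{m-1},\dots,t^{m-2e}$ in $\tilde F$. These are independent of $s$. Finally $N(P_\pi)=\Res(P_\pi,\tilde F)$, as $P_\pi$ has even degree. This proves the product formula.

Now suppose that $a=1$ and $\pi\nmid u$. Let $\OO_\pi$ be the unramified extension of $\OO$ with residue field $\F_\pi$. Let $t_0\in\OO_\pi$ lift the class of $t$ in $\F_\pi$, and put $z:=t-t_0$. By Hensel's lemma, $P_\pi$ is the product of the Galois conjugates of a quadratic polynomial
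\[
z^2+2b_1z+2b_0,\qquad b_0,b_1\in\OO_\pi .
\]
Let $R$ be the quotient of $\OO_\pi[[z]]$ by this quadratic. It is free over $\OO_\pi$ with basis $1,z$, and $\Res(P_\pi,\cdot)$ is the norm from $R$ to $\OO$.

Expand $F/U=\sum_j\phi_jz^j$ in $\OO_\pi[[z]]$, so that $\phi_j$ reduces to $\varphi^{[j]}\in\F_\pi$. Since $\varphi'=g^2/u^2$ vanishes to order exactly two at $\pi$, the coefficient $\phi_3$ is a unit. The derivative of $F/U$ is $P/U^2$, so
\[
\phi_1+2\phi_2z+3\phi_3z^2+4\phi_4z^3+\cdots=(2b_0+2b_1z+z^2)(c_0+c_1z+\cdots)
\]
for some $c_j\in\OO_\pi$. The coefficients of $z^2$ and $z^3$ give $c_0\equiv\phi_3$ and $c_1\equiv0$ modulo $2$. The first two coefficients then give
\[
\phi_1\equiv2b_0\phi_3\pmod4,\qquad\phi_2\equiv b_1\phi_3\pmod2 .
\]

Modulo $4R$ we have $z^2\equiv2b_1z+2b_0$, $z^3\equiv2b_0z$ and $z^4\equiv0$. Moreover $S$ has square congruent to $S(t_0)^2$ modulo $2R$, so $S^4\equiv S(t_0)^4$ modulo $4R$. Write $F/U+S^4=x_0+x_1z$ in $R$. Then $x_0$ reduces to $\varphi+s^4\in\F_\pi$, and
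\[
x_1\equiv\phi_1+2b_1\phi_2+2b_0\phi_3\equiv2b_1\phi_2\pmod4 .
\]
If $x_0$ is a unit, the norm of $x_0+x_1z$ to $\OO_\pi$ is
\[
x_0^2-2b_1x_0x_1+2b_0x_1^2\equiv x_0^2\big(1+4b_1^2\phi_2/x_0\big)\pmod8 .
\]
Here $b_1^2\phi_2\equiv\phi_2^3/\phi_3^2\pmod2$. We take the norm to $\OO$ and apply $\chi$. This gives the stated formula, the sign being $\chi(\Res(P_\pi,U))$.
\end{proof}

\begin{example}
Take $q=2$, $u=1$ and $f=t^5+t^3+t$, so that $g=\pi=t^2+t+1$ and $e=0$. The formula reads $\mu(f+s^4)=\pm\psi_\pi(1/s)$ for $\deg s\leq1$. For $s=1,t,t+1$ the polynomial $f+s^4$ has $2,3,1$ prime factors respectively, and $\psi_\pi(1/s)$ takes the values $1,-1,-1$.
\end{example}

\begin{proof}[Proof of Theorem \ref{short} for $p=2$]
Write $f'=g^2$, and put $m:=\lfloor n/2\rfloor$. For $f$ uniform in $M_n$, the polynomial $g$ is uniform in $M_m$ if $n$ is odd and in $G_m$ if $n$ is even. So for any non-zero $d\in A$, the probability that $g\neq0$ and $d\mid g$ is at most $1/|d|$. Let $b$ be the product of the small prime factors of $g$, with multiplicity. We claim that the following hold with probability $1-o(1)$.
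\begin{itemize}
\item[(1)] $\deg g\geq m-y$ and $\deg b\leq n^{1/2}$.
\item[(2)] No large prime $\pi\mid g$ satisfies $\pi^2\mid g$ or $\pi\mid f^{[2]}$.
\item[(3)] $g$ has a prime factor $\pi_0$ with $n^{5/6}\leq\deg\pi_0\leq n/8$.
\end{itemize}

The first part of (1) is clear. The second follows from Markov's inequality, as $1_{g\neq0}\deg b$ has mean $O(y)$. A large prime divides $g\neq0$ twice with probability at most $\sum_{\deg\pi>y}|\pi|^{-2}=o(1)$.

For the rest of (2), note that $g$ depends only on the coefficients of $f$ of odd index. Once these are fixed, the coefficients of index $2$ modulo $4$ make $f^{[2]}$ equal to a fixed polynomial plus $v^4$, with $v$ uniform in some $G_{m'}$ with $m'\geq y$. So each of the at most $n$ large primes dividing $g$ divides $f^{[2]}$ with probability at most $q^{-y}$.

For (3), the events $\pi\mid g$ with $\pi$ in the given range are pairwise independent, and their probabilities sum to $\frac16\log n+O(1)$. Chebyshev's inequality finishes the proof of the claim.

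Let $f$ satisfy (1)--(3), and apply Proposition \ref{evenformula} to each factor in \eqref{tomu}. By \eqref{wronsk}, the role of $g$ is played by $Q^2g/u_i$, and for every $i$ we have $e=n-1-2\deg g\leq2y$. The degree condition becomes $\deg(Q^4s^4)<n-2e$, which holds for all $s\in G_L$.

The small primes and $\pi_0$ together contribute a function $\Phi_1$ with period $Q^4b^2\pi_0$. This period has degree at most $n/8+O(n^{1/2})\leq L-y$. Let $r$ be the product of the remaining primes dividing $g$. By (1)--(3),
\[
0<m-y-n^{1/2}-n/8\leq\deg r\leq n/2-n^{5/6}\leq2L-n^{4/5}
\]
for large $n$. For $\pi\mid r$, choose $\theta,\gamma_\pi\in\F_\pi$ with
\[
\theta^4=f,\qquad\gamma_\pi^4=\frac{(f^{[2]})^3}{Q^4(f^{[3]})^2},
\]
and put $b_{\pi,i}:=(\theta+h_i)/Q$. These $k$ elements are distinct, and $\gamma_\pi\neq0$ by (2). By \eqref{wronsk} and \eqref{hasse}, the contribution of $\pi$ to the $i$-th factor of \eqref{tomu} is
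\[
\pm\psi_\pi\big(\gamma_\pi^4/(s+b_{\pi,i})^4\big)=\pm\tau_\pi(s+b_{\pi,i}).
\]
Lemma \ref{diff} now applies with $J=1$.
\end{proof}

This completes the proof of Theorem \ref{short}, and hence of Theorems \ref{main}, \ref{unif} and \ref{two}.

\appendix

\section{Basic properties of the seminorms}

The following facts are standard; compare \cite[Appendix A]{btz}.

\begin{lemma}\label{basic}
Let $k\geq1$, let $V$ be a subgroup of $G_n$, and let $F:M_n\to\R$.
\begin{itemize}
\item[(i)] The quantity $\|\cdot\|_{U^k(M_n,V)}$ is a seminorm, and $\|F\|_{U^k(M_n,V)}^{2^k}\leq\|F\|_\infty^{2^k-1}\,\E_{f\in M_n}|F(f)|$.
\item[(ii)] If $V'$ is a subgroup of $V$, then $\|F\|_{U^k(M_n,V)}\leq\|F\|_{U^k(M_n,V')}$.
\item[(iii)] Let $B_0,B_1,\dots,B_k:V^k\to[-1,1]$, and suppose that for $1\leq j\leq k$ the function $B_j$ does not depend on $v_j$. Then
\[
\Big|\E_{v\in V^k}\prod_{j=0}^kB_j(v)\Big|^{2^k}\leq\E_{v^0,v^1\in V^k}\prod_{\omega\in\{0,1\}^k}B_0(v_1^{\omega_1},\dots,v_k^{\omega_k}).
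\]
\end{itemize}
\end{lemma}

\begin{proof}
The seminorm is the $L^{2^k}$ average of the usual Gowers norms of $F$ on the cosets of $V$, which gives the first part of (i). For the second part, bound all but one of the factors by $\|F\|_\infty$.

For (ii), replace $V$ by $V'$ in one variable $v_j$ at a time. With the other variables fixed, the average over $f$ and $v_j$ has the form $\E_f|\E_{v_j\in V}F_1(f+v_j)|^2$. By Jensen's inequality, this does not decrease when $V$ is replaced by $V'$.

Part (iii) follows from $k$ applications of the Cauchy--Schwarz inequality, the $j$-th of which duplicates $v_j$ and removes all copies of $B_j$.
\end{proof}

\section{Proofs of the corollaries}\label{cor-sec}

\begin{proof}[Proof of Corollary \ref{phase}]
On the group $G_H$, the Gowers $U^k$ norm dominates the absolute value of the mean, and is unchanged on multiplication by $e^{2\pi iP}$. By H\"older's inequality, the quantity to be estimated is therefore at most $\|\lambda\|_{U^k(M_n,G_H)}$. For any fixed $H_0$ and large $n$, this is at most $\|\lambda\|_{U^k(M_n,G_{H_0})}$ by Lemma \ref{basic}(ii). Apply Theorem \ref{unif} and let $H_0\to\infty$.
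\end{proof}

\begin{proof}[Proof of Corollary \ref{sarnak}]
We follow the usual deduction of Sarnak's conjecture from Chowla's. Assume that $|F|\leq1$, and let $\eps>0$. Since the entropy is zero, for large $H$ there is a set $\Sigma\subset[-1,1]^{G_H}$ of size at most $\exp(\eps^2q^H)$ such that every sequence $(F(T_hz'))_{h\in G_H}$, with $z'\in Z$, is uniformly within $\eps$ of an element of $\Sigma$. For $n\geq H$ we then have
\[
\big|\E_{f\in M_n}\lambda(f)F(T_fz)\big|\leq\eps+\E_{f\in M_n}\max_{a\in\Sigma}\big|\E_{h\in G_H}\lambda(f+h)a_h\big| .
\]
By Theorem \ref{main}, the law of $(\lambda(f+h))_{h\in G_H}$ tends to that of independent uniform signs as $n\to\infty$ outside a set of density zero. For independent signs, Hoeffding's lemma bounds the expected maximum by $(2\eps^2+2q^{-H}\log2)^{1/2}$, which is at most $2\eps$ for large $H$. So the upper limit in the corollary is at most $3\eps$.
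\end{proof}

\begin{thebibliography}{99}

\bibitem{btz} V. Bergelson, T. Tao, T. Ziegler, \emph{An inverse theorem for the uniformity seminorms associated with the action of $\F_p^\infty$}, Geom. Funct. Anal. \textbf{19} (2010), 1539--1596.

\bibitem{carmon} D. Carmon, \emph{The autocorrelation of the M\"obius function and Chowla's conjecture for the rational function field in characteristic 2}, Philos. Trans. Roy. Soc. A \textbf{373} (2015).

\bibitem{cr} D. Carmon, Z. Rudnick, \emph{The autocorrelation of the M\"obius function and Chowla's conjecture for the rational function field}, Q. J. Math. \textbf{65} (2014), 53--61.

\bibitem{chowla} S. Chowla, \emph{The Riemann Hypothesis and Hilbert's Tenth Problem}, Gordon and Breach, 1965.

\bibitem{ccg} B. Conrad, K. Conrad, R. Gross, \emph{Prime specialization in genus 0}, Trans. Amer. Math. Soc. \textbf{360} (2008), 2867--2908.

\bibitem{gr} S. W. Graham, C. J. Ringrose, \emph{Lower bounds for least quadratic non-residues}, in: Analytic Number Theory, Progr. Math. 85, Birkh\"auser, 1990, 269--309.

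\bibitem{hb} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. \textbf{47} (1978), 149--170.

\bibitem{kmt} O. Klurman, A. P. Mangerel, J. Ter\"av\"ainen, \emph{Correlations of multiplicative functions in function fields}, Mathematika \textbf{69} (2023), 155--231.

\bibitem{mrttz} K. Matom\"aki, M. Radziwi\l\l, T. Tao, J. Ter\"av\"ainen, T. Ziegler, \emph{Higher uniformity of bounded multiplicative functions in short intervals on average}, Ann. of Math. \textbf{197} (2023), 739--857.

\bibitem{moreno} C. J. Moreno, O. Moreno, \emph{Exponential sums and Goppa codes. I}, Proc. Amer. Math. Soc. \textbf{111} (1991), 523--531.

\bibitem{rosen} M. Rosen, \emph{Number Theory in Function Fields}, Graduate Texts in Mathematics 210, Springer, 2002.

\bibitem{ss} W. Sawin, M. Shusterman, \emph{On the Chowla and twin primes conjectures over $\F_q[T]$}, Ann. of Math. \textbf{196} (2022), 457--506.

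\bibitem{schmidt} W. M. Schmidt, \emph{Equations over Finite Fields: An Elementary Approach}, Lecture Notes in Mathematics 536, Springer, 1976.

\bibitem{swan} R. G. Swan, \emph{Factorization of polynomials over finite fields}, Pacific J. Math. \textbf{12} (1962), 1099--1106.

\bibitem{tao-two} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem{tao-equiv} T. Tao, \emph{Equivalence of the logarithmically averaged Chowla and Sarnak conjectures}, in: Number Theory -- Diophantine Problems, Uniform Distribution and Applications, Springer, 2017, 391--421.

\bibitem{tt-odd} T. Tao, J. Ter\"av\"ainen, \emph{Odd order cases of the logarithmically averaged Chowla conjecture}, J. Th\'eor. Nombres Bordeaux \textbf{30} (2018), 997--1015.

\bibitem{tt-scales} T. Tao, J. Ter\"av\"ainen, \emph{The structure of correlations of multiplicative functions at almost all scales, with applications to the Chowla and Elliott conjectures}, Algebra Number Theory \textbf{13} (2019), 2103--2150.

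\bibitem{tz} T. Tao, T. Ziegler, \emph{The inverse conjecture for the Gowers norm over finite fields in low characteristic}, Ann. Comb. \textbf{16} (2012), 121--188.

\end{thebibliography}

\end{document}
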